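\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\half}{\tfrac12}
\newcommand{\bx}{\bar x}

\begin{document}

\title{Absence of a normalizable vacuum and the structure of the spectrum in $D=4$ supersymmetric Yang-Mills quantum mechanics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that $D=4$ supersymmetric Yang-Mills quantum mechanics has no normalizable state of zero energy, for any compact gauge group. For a semisimple group of dimension $d$ and rank $r$, it follows that the sector with $n_F$ fermions has a gap if and only if $|n_F-d|>r$. For SU(2), the list of channels with a continuum, found numerically by Campostrini and Wosiek, is derived for all angular momenta. Each of these channels contains infinitely many localized states. One family of degeneracies among supermultiplets is shown to be exact.
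\end{abstract}

\section{Introduction}

This paper concerns the supersymmetric Yang-Mills quantum mechanics (SYMQM) \cite{CH} obtained by reducing the $D=4$ field theory to a point. The model belongs to a family, $D=3,4,6,10$, whose last member is the matrix model of M-theory \cite{BFSS}. The potential has flat valleys and the fermions keep them open, so the spectrum reaches down to zero \cite{dWLN}. Whether zero is an eigenvalue is then a delicate question. It has long been expected that this happens only for $D=10$.

Campostrini and Wosiek \cite{CW} diagonalized the $D=4$, SU(2) Hamiltonian in a cut Fock space. They found a continuum in certain channels of fermion number and angular momentum, localized states at the same energies, and unexplained degeneracies. Their picture has the vacuum in the continuum, with no localized state contributing to the Witten index. A calculation at finite cutoff cannot establish this. Indeed, a later numerical study found evidence for four ground states and described their existence as an open question \cite{AC}.

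Our main result settles the question for all gauge groups at once.

\begin{theorem}\label{main}
For every compact connected gauge group of positive dimension, $D=4$ SYMQM has no nonzero, square-integrable, gauge-invariant state of zero energy.
\end{theorem}

The proof uses neither an index nor a Born-Oppenheimer expansion. We approximate a hypothetical zero mode by rapidly decreasing solutions of $Q_1A=0$, and also by rapidly decreasing solutions of $Q_1^\dagger B=0$. An anisotropic dilation then shows that $A$ and $B$ are orthogonal (Section~\ref{new}). In Section~\ref{results} we deduce which fermionic sectors have a gap. We also prove, for SU(2), the channel structure observed in Ref.~\cite{CW}.

Recently the existence and uniqueness of the $D=10$, SU($N$) ground state has been proved \cite{OAI}. For $N=2$ an index-free argument, which involves excluding zero modes with a vanishing tail, is given in Ref.~\cite{Thr}.

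Asymptotic completeness of scattering for $D=4$ and $D=6$ has been proved by Qi \cite{Qi}. The channels there are built from the normalizable states of separating fragments, which enter as an input. Theorem~\ref{main} shows that for $D=4$ every non-abelian fragment has strictly positive rest energy.

\section{The system and earlier results}

\subsection{Definitions}

Let $G$ be a compact connected group of dimension $d\ge1$ and rank $r$. Its Lie algebra $\fg$ carries an invariant scalar product, and $c_{abc}$ are the structure constants in an orthonormal basis. The bosonic coordinates are three vectors $x^k\in\fg$, with derivatives $\partial_a^k=\partial/\partial x_a^k$. The fermions obey $\{f_{a\alpha},f^\dagger_{b\beta}\}=\delta_{ab}\delta_{\alpha\beta}$, where $\alpha,\beta=1,2$. Physical states are square-integrable functions of $x$, with values in the fermionic Fock space, annihilated by
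\begin{equation}
{\cal G}_a=-ic_{abc}\,(x_b^k\partial_c^k+f_b^\dagger f_c).
\end{equation}
With the coupling scaled to one, the Hamiltonian is
\begin{equation}
H=-\half\Delta+\half|\nabla W|^2+H_F(x),\qquad
H_F=ic_{abc}\,x_c^k\,f_a^\dagger\sigma^kf_b ,
\end{equation}
where $W=\langle x^1,[x^2,x^3]\rangle$, so that $\nabla W=([x^2,x^3],[x^3,x^1],[x^1,x^2])$.

Let $n_1,n_2$ count the fermions with spin up and down. The fermion number $n_F=n_1+n_2$ and the angular momentum are conserved. We write
\begin{equation}
J^3=L^3+S^3,\qquad L^3=-i(x^1\!\cdot\partial^2-x^2\!\cdot\partial^1),\qquad S^3=\half(n_1-n_2).
\end{equation}
A \emph{sector} has fixed $n_F$, and a \emph{channel} $(n_F,j)$ has fixed spin $j$ as well.

\subsection{The supercharges}

For a real polynomial $U$ put $U_a^k=\partial_a^kU$, $U_{ab}^{kl}=\partial_a^k\partial_b^lU$, and
\begin{equation}
Q^\dagger_\alpha(U)=(f_a^\dagger\sigma^k)_\alpha(\partial_a^k+U_a^k),\qquad
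Q_\alpha(U)=(\sigma^kf_a)_\alpha(-\partial_a^k+U_a^k).
\end{equation}
When no argument is shown, $U=W$. The operators $D_a^k=\partial_a^k+U_a^k$ commute, so the $Q^\dagger_\alpha(U)$ anticommute. In particular
\begin{equation}\label{Q1}
Q_1^\dagger(U)=f^\dagger_{a1}D_a^3+f_{a2}^\dagger(D_a^1+iD_a^2)
\end{equation}
squares to zero. For rotation-invariant $U$ it raises $n_F$ by one and $J^3$ by $\half$.

From $\sigma^k\sigma^l=\delta^{kl}+i\epsilon_{klm}\sigma^m$ one obtains
\begin{align}
\{Q_\alpha(U),Q_\beta^\dagger(U)\}={}&\delta_{\alpha\beta}(-\Delta+|\nabla U|^2-\Delta U)
+2i\epsilon_{klm}\sigma^m_{\alpha\beta}\,U_a^k\partial_a^l\nonumber\\
&+2U_{ab}^{kl}\,(f_b^\dagger\sigma^l)_\beta(\sigma^kf_a)_\alpha. \label{alg}
\end{align}
We have $W_{ab}^{kl}=c_{abc}\epsilon_{klm}x_c^m$ and $\Delta W=0$. The trace of Eq.~(\ref{alg}) therefore gives, without use of the Gauss law,
\begin{equation}\label{trace}
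H=\tfrac14\sum_\alpha\{Q_\alpha,Q_\alpha^\dagger\}.
\end{equation}

The contraction of Eq.~(\ref{alg}) with $\sigma^3_{\beta\alpha}$ is linear in $U$. It equals
\[
4i(U^1\!\cdot\partial^2-U^2\!\cdot\partial^1)+2U_{ab}^{kl}f_b^\dagger\sigma^l\sigma^3\sigma^kf_a .
\]
Using $\epsilon_{klm}\sigma^l\sigma^3\sigma^k=2i\delta_{m3}$ and $\sigma^k\sigma^3\sigma^k=-\sigma^3$, we find for $U_\mu=W+\half\mu|x|^2$
\begin{equation}\label{diff}
\{Q_1(U_\mu),Q_1^\dagger(U_\mu)\}-\{Q_2(U_\mu),Q_2^\dagger(U_\mu)\}=4x_a^3{\cal G}_a-4\mu J^3 .
\end{equation}
This is part of the known algebra of the mass-deformed model \cite{KP,ADD,AC}.

Define
\[
{\cal D}_\mu=Q_1(U_\mu)+Q_1^\dagger(U_\mu).
\]
It is a symmetric first-order operator with smooth coefficients and constant leading part. By Chernoff's theorem \cite{Che}, such an operator and all its powers are essentially self-adjoint on $C_c^\infty$. The square ${\cal D}_\mu^2=\{Q_1(U_\mu),Q_1^\dagger(U_\mu)\}$ commutes with $G$, $n_F$ and $J^3$. Averaging over these symmetries gives a core in each of their eigenspaces.

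On physical states $2H={\cal D}_0^2$, so $H$ has an unambiguous self-adjoint realization. The second anticommutator in Eq.~(\ref{diff}) is nonnegative, hence
\begin{equation}\label{bps}
{\cal D}_\mu^2\ \ge\ -4\mu J^3\qquad\hbox{on physical states.}
\end{equation}

\subsection{Earlier results}

The spectrum in the sector $n_F=0$ is discrete \cite{LS}. For SU(2), Ref.~\cite{CW} found a continuum for $n_F=3$ at all $j$, and for $n_F=2,4$ at even $j$ only. The channel $(2,0)$ was studied in detail by van Baal \cite{vB}, and the SU(3) model by Ambrozi\'nski \cite{Amb}.

Three kinds of analytic results bear on the vacuum.
\begin{itemize}
\item Index calculations give zero for $D=4$ \cite{Yi,SS,MNS,KS}. They need a boundary term at infinity, which is evaluated in the effective theory of the valleys.
\item For SU(2), the formal asymptotic solutions at large distance are not normalizable \cite{HY2,FGHHY}. This does not exclude a solution decreasing faster than every power.
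\item A normalizable zero mode must be a rotational singlet. This was proved by Hasler and Hoppe \cite{HH}, following Sethi and Stern \cite{SS2}.
\end{itemize}
Together these make a strong case for Theorem~\ref{main}, but we know of no earlier proof of it. Absence of a ground state has been proved for $D=3$ and SU(2) \cite{FH}. For $D=3$, Hoppe and Yau \cite{HY1} proposed to show absence through the orthogonality of solutions of $Q\chi=0$ and $Q^\dagger\Psi=0$. We use that criterion too.

\section{The new approach}\label{new}

A direct comparison of the two equations $Q_1A=0$ and $Q_1^\dagger B=0$ is obstructed by slow decay along the valleys. The first step removes this obstruction, and the second makes the comparison.

\subsection{Rapidly decreasing approximations of a zero mode}

We combine Witten's conjugation of the supercharges \cite{Wit} with a gap estimate in the manner of H\"ormander \cite{Hor}. The gap is supplied by Eq.~(\ref{bps}).

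\begin{lemma}\label{approx}
Let $\Psi\ne0$ be a physical state with $H\Psi=0$ and with definite $n_F$ and $J^3$. Then $J^3\Psi=0$. Moreover, there are Schwartz functions $A_m,B_m$ such that
\[
Q_1A_m=0,\qquad Q_1^\dagger B_m=0,\qquad J^3B_m=0,
\]
and both converge to $\Psi$ in $L^2$ as $m\downarrow0$.
\end{lemma}

\begin{proof}
The state $\Psi$ is smooth by elliptic regularity, and ${\cal D}_0\Psi=0$. Take a smooth function $\chi$ equal to one on $[0,1]$ and to zero beyond $2$. Put $\chi_m=\chi(\sqrt m\,|x|)$ and $\Phi=\chi_m\Psi$. For both signs $\mu=\pm m$,
\begin{equation}\label{small}
\frac1m\,\|{\cal D}_\mu\Phi\|^2\le C\int\Big(\frac{|\nabla\chi_m|^2}{m}+m|x|^2\chi_m^2\Big)|\Psi|^2\ \longrightarrow\ 0 .
\end{equation}
The limit follows by dominated convergence, since the bracket is uniformly bounded and tends to zero pointwise.

Let $J^3\Psi=M\Psi$. For one of the two signs, Eq.~(\ref{bps}) gives $\|{\cal D}_\mu\Phi\|^2\ge4m|M|\,\|\Phi\|^2$. Hence $M=0$, which recovers the result of Ref.~\cite{HH}.

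Let $\Pi_\mu$ be the spectral projection of ${\cal D}_\mu^2$ on $[0,m]$, and put $\Phi_\mu=\Pi_\mu\Phi$. By Eq.~(\ref{small}),
\[
\|\Phi-\Phi_\mu\|^2\le m^{-1}\|{\cal D}_\mu\Phi\|^2\to0 ,
\]
so $\Phi_\mu\to\Psi$. The projection commutes with ${\cal D}_\mu$, $n_F$ and $J^3$. Separating the components of ${\cal D}_\mu\Phi_\mu=\Pi_\mu{\cal D}_\mu\Phi$ by fermion number gives
\[
Q_1^\dagger(U_\mu)\Phi_\mu=\Pi_\mu Q_1^\dagger(U_\mu)\Phi,\qquad
Q_1(U_\mu)\Phi_\mu=\Pi_\mu Q_1(U_\mu)\Phi .
\]

Take $\mu=-m$. The physical state $Q_1^\dagger(U_\mu)\Phi$ has $J^3=\half$, and on such states ${\cal D}_\mu^2\ge2m$. It is therefore annihilated by $\Pi_\mu$. For $\mu=m$ the same holds for $Q_1(U_\mu)\Phi$, which has $J^3=-\half$. Thus
\begin{equation}
Q_1^\dagger(U_{-m})\Phi_{-m}=0,\qquad Q_1(U_m)\Phi_m=0 .
\end{equation}
Both operators are conjugates of the undeformed ones by the \emph{same} Gaussian:
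\[
Q_1^\dagger(U_{-m})=e^{m|x|^2/2}\,Q_1^\dagger\,e^{-m|x|^2/2},\qquad
Q_1(U_{m})=e^{m|x|^2/2}\,Q_1\,e^{-m|x|^2/2}.
\]
Hence $A_m=e^{-m|x|^2/2}\Phi_m$ and $B_m=e^{-m|x|^2/2}\Phi_{-m}$ solve the required equations. They converge to $\Psi$ because the Gaussian is bounded by one and tends to one pointwise.

It remains to check the decay. The state $\Phi_\mu$ lies in the domain of every power of ${\cal D}_\mu^2$. By Eq.~(\ref{alg}), this operator is $-\Delta$ plus lower-order terms with polynomial coefficients. Rescale the ball of radius $(1+|x|)^{-2}$ around $x$ to unit size. The coefficients and their derivatives are then bounded uniformly in $x$. Interior elliptic estimates and Sobolev embedding show that each derivative of $\Phi_\mu$ grows at most polynomially. So $A_m$ and $B_m$ are Schwartz functions.
\end{proof}

\subsection{An anisotropic dilation}

The function $W$ is invariant under
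\[
(x^1,x^2,x^3)\to(e^tx^1,\,e^tx^2,\,e^{-2t}x^3).
\]
This is not a symmetry of $H$. Combined with a non-unitary rescaling of the fermions, however, it preserves the equation $Q_1^\dagger B=0$.

\begin{lemma}\label{pair}
Let $A,B$ be Schwartz functions with $Q_1A=0$, $Q_1^\dagger B=0$ and $J^3B=0$. Then $\langle A,B\rangle=0$.
\end{lemma}

\begin{proof}
Define
\begin{equation}
B_t(x)=e^{-3tS^3}B(e^tx^1,e^tx^2,e^{-2t}x^3),\qquad
\Lambda=x^1\!\cdot\partial^1+x^2\!\cdot\partial^2-2x^3\!\cdot\partial^3 .
\end{equation}
Then $dB_t/dt=(\Lambda-3S^3)B_t$ and $J^3B_t=0$.

Move $Q_1^\dagger$, in the form (\ref{Q1}), through the transformation. The first term acquires the factor $e^{3t/2}e^{-2t}$ and the second acquires $e^{-3t/2}e^{t}$. The two factors agree, so
\[
Q_1^\dagger B_t=e^{-t/2}(Q_1^\dagger B)_t=0 .
\]

Now introduce
\[
s=(x_a^1-ix_a^2)f_{a2}-2x_a^3f_{a1}.
\]
The canonical relations give
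\[
\{Q_1^\dagger,s\}=(x^1-ix^2)\cdot(D^1+iD^2)+2n_2-2x^3\!\cdot D^3-2n_1 .
\]
Since $x^k\cdot\partial^lW=\delta^{kl}W$, the interaction contributes $2W-2W=0$. What remains is
\begin{equation}
\{Q_1^\dagger,s\}=\Lambda-L^3-4S^3=\Lambda-3S^3-J^3 .
\end{equation}
Consequently $dB_t/dt=Q_1^\dagger sB_t$, and
\[
\frac{d}{dt}\langle A,B_t\rangle=\langle Q_1A,sB_t\rangle=0 .
\]
Integration by parts is allowed because all functions are in the Schwartz class.

We evaluate this constant as $t\to+\infty$. The Pauli principle gives $|S^3|\le d/2$. The $2d$ coordinates $x^1,x^2$ are squeezed by $e^{-t}$. Therefore
\begin{equation}
|\langle A,B_t\rangle|\le e^{3dt/2}\,e^{-2dt}
\Big(\int\sup_{x^1,x^2}|A|\;dx^3\Big)\Big(\int\sup_{x^3}|B|\;dx^1dx^2\Big).
\end{equation}
Both integrals are finite, so the right-hand side is $O(e^{-dt/2})$. Hence $\langle A,B\rangle=0$.
\end{proof}

\section{Results}\label{results}

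\subsection{The vacuum}

\begin{proof}[Proof of Theorem~\ref{main}]
If the kernel of $H$ is nontrivial, it contains a state $\Psi\neq0$ with definite $n_F$ and $J^3$. Lemmas~\ref{approx} and~\ref{pair} then give
\[
\|\Psi\|^2=\lim_{m\downarrow0}\langle A_m,B_m\rangle=0,
\]
a contradiction.
\end{proof}

The number of normalizable vacua is thus zero in every channel, and the $L^2$ Witten index vanishes without any cancellation. The value $1/4$ of the regularized SU(2) index \cite{Yi,SS,CW} receives no contribution from a bound state at threshold. The four levels of Ref.~\cite{AC}, which approach zero with the mass, cannot tend to normalizable ground states. Solutions which approach a constant along the valley \cite{vB,FGHHY} are not affected.

\subsection{Fermionic sectors: gaps and thresholds}

Let $E_\fg(n)$ be the bottom of the spectrum in the sector $n_F=n$, with $E_\fg(n)=\infty$ outside $0\le n\le2d$. Inside this range it is finite. Indeed, a generic triple $x$ generates $[\fg,\fg]$, so its stabilizer acts trivially on the fermions and no sector is empty.

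A \emph{Levi subalgebra} $\fl$ of a semisimple $\fg$ will mean the centralizer of a nonzero element. It has rank $r$, dimension $d_\fl<d$ and a nontrivial center. There are finitely many up to conjugation. They are the gauge algebras left unbroken along the valleys.

\begin{proposition}\label{hvz}
For semisimple $\fg$, the essential spectrum in the sector $n_F=n$ is $[\Sigma_n,\infty)$, where
\begin{equation}\label{thr}
\Sigma_n=\min_\fl E_\fl(n-d+d_\fl).
\end{equation}
It is empty if $\Sigma_n=\infty$.
\end{proposition}

We do not claim this threshold structure as new. It is the one described by Qi \cite{Qi}, who also located the SU(3), $n_F=4$ threshold, and its mechanism goes back to Ref.~\cite{dWLN}. A direct proof is given in the Appendix, where it is also adapted to fixed $j$. Equation~(\ref{thr}) alone does not say where the gaps are, since a zero mode of $\fg$ or of a subalgebra could close them. Theorem~\ref{main} supplies the missing information.

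\begin{theorem}\label{sectors}
Let $\fg$ be semisimple and let $d_*$ be the largest dimension of a Levi subalgebra.
\begin{itemize}
\item[(a)] If $|n_F-d|\le r$, the spectrum is $[0,\infty)$ and zero is not an eigenvalue.
\item[(b)] If $r<|n_F-d|\le d_*$, the spectrum is bounded away from zero and contains a half-line.
\item[(c)] If $|n_F-d|>d_*$, the spectrum is discrete and strictly positive.
\end{itemize}
\end{theorem}

\begin{proof}
The number $E_\fl(n-d+d_\fl)$ is finite exactly when $|n-d|\le d_\fl$. This decides when the essential spectrum is empty. For a Cartan subalgebra the model is free and this number is zero, which proves (a).

It remains to show that $E_\fg(n)=0$ implies $|n-d|\le r$. We prove this for all compact $\fg$ by induction on the dimension, starting from the zero algebra, for which $E(0)=0$.

Suppose that $\fg$ has a center of dimension $k>0$. The center decouples, so
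\[
E_\fg(n)=\min_{0\le p\le2k}E_{[\fg,\fg]}(n-p).
\]
If this vanishes, then $|n-p-(d-k)|\le r-k$ for some $p$, and hence $|n-d|\le r$.

Suppose that $\fg$ is semisimple and $E_\fg(n)=0$. By Theorem~\ref{main} zero is not an eigenvalue, so it belongs to the essential spectrum. By Eq.~(\ref{thr}), $E_\fl(n-d+d_\fl)=0$ for some $\fl$. Since $\fl$ has rank $r$ and smaller dimension, $|n-d|\le r$.
\end{proof}

For SU($N$) one has $d_*=(N-1)^2$. The gapless sectors are precisely
\[
N(N-1)\le n_F\le(N-1)(N+2).
\]
The spectrum is discrete precisely for $n_F<2N-2$ and in the particle-hole images of these sectors. For SU(3) this makes $n_F=6$ the first gapless sector, as the data of Ref.~\cite{Amb} suggested.

\subsection{SU(2): continuum and localized states}

\begin{theorem}\label{su2}
For SU(2), the spectrum in the channel $(n_F,j)$ is $[0,\infty)$ if $n_F=3$, or if $n_F=2,4$ and $j$ is even. Each of these channels contains normalizable eigenstates of arbitrarily large energy. In all other channels the spectrum is discrete and strictly positive.
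\end{theorem}

The eigenstates are obtained as supersymmetric images of discrete channels. This idea appears in Ref.~\cite{JW}, and Sethi \cite{Se} has used it rigorously for D0--D4 systems.

\begin{proof}
Regard $x_a^k$ as a $3\times3$ matrix, on which $K=\mathrm{SU}(2)\times\mathrm{Spin}(3)$ acts. Up to multiplicity, the channel $(n_F,j)$ consists of the $K$-invariant wave functions with an additional index in the spin-$j$ space $V_j$.

Every valley direction is $K$-conjugate to $\bx=\mathrm{diag}(0,0,1)$. The stabilizer $K_0$ of $\bx$ is generated by the color and space rotations about the third axis, and by the simultaneous rotation $w$ by $\pi$ about the first axis. The heavy fermions have the ground state
\[
\omega=f^\dagger_{+,1}f^\dagger_{-,2}|0\rangle,\qquad f^\dagger_\pm=(f_1^\dagger\pm if_2^\dagger)/\sqrt2 ,
\]
where the subscripts $1,2$ in the second formula are colors. This state is neutral under both axial rotations. The element $w$ exchanges $f_+^\dagger$ with $f_-^\dagger$ and acts on the spin as $i\sigma^1$, so it also leaves $\omega$ fixed.

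Let $F_p$ be the space of states of $p$ light fermions $f^\dagger_{3\alpha}$. In Appendix~\ref{fixedj} we show that the essential spectrum is $[0,\infty)$ if $F_{n_F-2}\otimes V_j$ contains a nonzero $K_0$-invariant vector, and is empty otherwise.

The spaces $F_0$ and $F_2$ are trivial representations of $K_0$. An invariant vector must then be the weight-zero vector of $V_j$, on which $w=(-1)^j$. So $j$ must be even. In $F_1\otimes V_j$ the weight-zero subspace is spanned by two vectors which $w$ exchanges, with $w^2=1$. So there is one invariant vector for each half-integer $j$. This gives the list of channels. Positivity in the others follows from Theorem~\ref{main}.

The operator $Y=Q_1^\dagger Q_2^\dagger$ is a rotational scalar, commutes with $H$, and obeys $\|Y\Phi\|\le2\|H\Phi\|$. Apply it to the discrete channels $(0,j)$ with $j$ even, and $(1,j)$ with any $j$. These channels are not empty. With $z=x^1+ix^2$, highest-weight states are obtained by multiplying
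\[
|0\rangle,\qquad x_a^k(f_a^\dagger\sigma^k)_1|0\rangle,\qquad z_af^\dagger_{a1}|0\rangle
\]
by powers of $z\cdot z$ and by a radial cutoff.

Take a nonzero $\Phi\in C_c^\infty$ in one of these channels, and a real $K$-invariant polynomial $P$. As $\kappa\to\infty$,
\[
Y(e^{i\kappa P}\Phi)=-\kappa^2e^{i\kappa P}\eta_1^\dagger\eta_2^\dagger\Phi+O(\kappa),\qquad
\eta_\alpha^\dagger=(f_a^\dagger\sigma^k)_\alpha\,\partial_a^kP .
\]
For $n_F=0$ the leading term is nonzero with $P=|x|^2$. For $n_F=1$ it vanishes at $x$ only if $\Phi(x)$ lies in the plane spanned by the $\eta^\dagger_\alpha|0\rangle$. Every $x$ is $K$-conjugate to a diagonal matrix, where
\begin{equation}\label{bdef}
\eta_\alpha^\dagger=\sum_a(\partial_a^aP)\,b_{a\alpha}^\dagger,\qquad b_a^\dagger=f_a^\dagger\sigma^a\quad\hbox{(no sum).}
\end{equation}
The gradients of $|x|^2$ and $\det x$ are generically independent, so the corresponding two planes meet only in zero. Hence the leading term is nonzero for at least one choice of $P$.

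Thus $Y$ is unbounded on the channel, and it cannot annihilate all but finitely many eigenstates. The nonzero images are eigenstates in $(2,j)$ or $(3,j)$ with unbounded energies. Particle-hole symmetry gives the same for $(4,j)$.
\end{proof}

\subsection{SU(2): degenerate supermultiplets}

In the tables of Ref.~\cite{CW} the energies $6.015$, $7.839$ and $9.441$ occur both in the channel $(0,2)$ and in the channel $(3,\half)$. Supersymmetry does not relate these channels. The coincidence comes from the symmetry $x\to x^T$ of the bosonic Hamiltonian $H_B=-\half\Delta+\half|\nabla W|^2$, which exchanges color with space.

\begin{proposition}
Every eigenvalue in the channel $(0,2)$ is an eigenvalue in the channel $(3,\half)$. This also holds at any cutoff on the total number $n_B$ of bosonic quanta.
\end{proposition}

\begin{proof}
A multiplet in $(0,2)$ is a gauge-invariant, rotation-covariant, symmetric traceless tensor $\tau_{ij}(x)$. Then $\tilde\tau_{ab}(x)=\tau_{ab}(x^T)$ is a color tensor and a rotational scalar. With $\epsilon=i\sigma^2$, let
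\[
[ab]=f^\dagger_{a\alpha}\epsilon_{\alpha\beta}f^\dagger_{b\beta},\qquad
[ab]_i=f^\dagger_{a\alpha}(\sigma^i\epsilon)_{\alpha\beta}f^\dagger_{b\beta},
\]
and define the gauge-invariant doublet
\begin{equation}
\Psi_\gamma[\tau]=\Big(\tau_{ij}\,\epsilon_{abc}\,[ab]_i\,(f_c^\dagger\sigma^j)_\gamma
-4\,\tilde\tau_{ab}\,\epsilon_{bcd}\,[ac]\,f^\dagger_{d\gamma}\Big)|0\rangle .
\end{equation}
The fermions in the two terms carry color spin $0$ and $2$, so the terms are orthogonal. The map $\tau\mapsto\Psi$ is therefore a nonzero multiple of an isometry. It commutes with $H_B$ and with $n_B$. It suffices to show that $H_F\Psi=0$ at diagonal $x=\mathrm{diag}(x_1,x_2,x_3)$.

There $\tau=\tilde\tau$ is diagonal, by invariance under simultaneous rotations by $\pi$ about the axes. By linearity and cyclic symmetry we may take $\tau=\mathrm{diag}(1,-1,0)$. Put $e_0=[12]f^\dagger_{3\gamma}|0\rangle$ and $e_i=[12]_i(f_3^\dagger\sigma^i)_\gamma|0\rangle$, with no sum over $i$.

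A combination $\sum v_ie_i$ with $v_1+v_2+v_3=0$ couples spin $2$ to spin $\half$. It thus lies in the spin-$\frac32$ part of the three-fermion space and is symmetric in the three spin indices. The first term of $\Psi$ is then $6(e_1-e_2)$. The identity $[12]f^\dagger_3+[23]f_1^\dagger+[31]f_2^\dagger=0$ reduces the second term to $-12e_0$.

Let $e_i'$ be defined like $e_i$, with $f^\dagger$ replaced by the $b^\dagger$ of Eq.~(\ref{bdef}). Multiplying the Pauli matrices gives $e_1'=-ie_2$, $e_2'=ie_1$ and $e_3'=ie_0$. Hence
\[
\Psi_\gamma=6(e_1-e_2-2e_0)=-6i(e_1'+e_2'-2e_3').
\]
The coefficients add up to zero, so this state is symmetric in the spin indices of $b_1^\dagger b_2^\dagger b_3^\dagger$. On the other hand,
\[
H_F=\sum_{a,b,c\ \mathrm{distinct}}x_c\,b_a^\dagger b_b .
\]
Each term puts two fermions with symmetrized spins into the same color, which gives zero.
\end{proof}

Ref.~\cite{CW} assigns the lowest of these $(3,\half)$ states to the supermultiplets $2(1)$, whose lowest member has $n_F=2$ and $j=1$. Their degeneracy with the supermultiplets $0(2)$ is therefore exact.

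\section{Summary and outlook}

The $D=4$ model has no normalizable vacuum, whatever the compact gauge group. For a semisimple group, exactly the $2r+1$ central fermionic sectors are gapless. For SU(2), the channels with a continuum are those found in Ref.~\cite{CW}, at every angular momentum, and each of them contains infinitely many localized states.

Several questions remain. We have not computed the continuum contribution $1/4$ to the regularized index. The degeneracies which Ref.~\cite{CW} reports near $E=6.4$ and $8.1$ involve other supermultiplets than those treated above, and we do not know whether they are exact. Finally, Lemma~\ref{approx} relies on a mass deformation generated by a Gaussian that decreases in all directions, so the proof does not carry over as it stands to $D=3$ or $D=6$.

\appendix

\section{The essential spectrum}

Here we prove Proposition~\ref{hvz} and its version at fixed $j$. We write $h[\Phi]$ for the quadratic form of $H$, and $h_\fl$ for that of the model with algebra $\fl$. Both are nonnegative by Eq.~(\ref{trace}).

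\subsection{Coordinates along a valley}

Fix a commuting triple $\bx$ with $|\bx|=1$. Its centralizer $\fl$ is a Levi subalgebra, and every Levi subalgebra arises in this way. The stabilizer $L\subset G$ is connected, being the centralizer of a torus. Put $\fm=\fl^\perp$ and
\[
(x\times x')^k=\epsilon_{kij}[x^i,x'^j],\qquad\hbox{so that}\quad\nabla W=\half\,x\times x .
\]

The space $\fm$ is a sum of real root planes. On each of them $\mathrm{ad}\,\bx^k$ is $\rho^k$ times a rotation by $\pi/2$, for some nonzero $\rho\in\mathbb R^3$. Split $\fm^3={\cal T}\oplus{\cal N}$ into polarizations parallel and orthogonal to $\rho$. Then $\cal T$ is tangent to the gauge orbit of $\bx$ and $\bx\times{\cal T}=0$. On the part of $\cal N$ belonging to one plane, $|\bx\times y|=|\rho||y|$.

For small $\varepsilon$, consider the tube of radius $\varepsilon R$ around the orbit of $R\bx$. By the slice theorem, a physical state supported there is equivalent to an $L$-invariant function on the slice
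\[
x=u+y,\qquad u\in\fl^3,\quad y\in{\cal N},\quad|x-R\bx|\le\varepsilon R .
\]
The measure is ${\cal J}\,du\,dy$, with $\cal J$ smooth, positive and homogeneous. Thus $|\nabla\log{\cal J}|\le C/R$. We put $\varphi=\sqrt{\cal J}\,\Phi$ on the slice. The $\fm$-component of $\nabla W$ is $R\,\bx\times y+O(\varepsilon R|y|)$, so
\begin{equation}\label{pot}
|\nabla W|^2\ge(1-C\varepsilon)R^2|\bx\times y|^2\ge cR^2|y|^2 .
\end{equation}

The transverse Hamiltonian is
\[
H_R=-\half\Delta_y+\half R^2|\bx\times y|^2+R\,H_F(\bx).
\]
Each root plane contributes four oscillators of frequency $R|\rho|$. It also contributes two fermionic modes of energy $-R|\rho|$ and two of energy $R|\rho|$. Hence $H_R$ has a unique ground state $\Omega_R$, with zero energy and $d-d_\fl$ fermions, and a gap of at least $cR$. The two filled modes of a plane have opposite charges under a maximal torus. So the character by which the connected group $L$ acts on $\Omega_R$ is trivial.

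\subsection{Splitting the energy}

Consider normalized physical states supported in such tubes, with $R\to\infty$ and $\varepsilon\to0$. Assume that
\begin{equation}\label{hyp}
|y|\le CR^{1/4}\ \hbox{on the support},\qquad
\|\nabla\Phi\|^2+\big\||\nabla W|\Phi\big\|^2\le CR .
\end{equation}
By Eq.~(\ref{pot}), $\||y|\varphi\|=O(R^{-1/2})$ and $\||y|^2\varphi\|=O(R^{-1/4})$. Replacing $\Phi$ by $\varphi$ in a kinetic term changes its integral by $O(R^{-1/2})$.

Let $P(x)$ be the projector on $\fm$ at points of the slice, extended covariantly to the tube. Then $|\nabla P|\le C/R$. Define
\[
Q'^\dagger_\alpha=(f_b^\dagger\sigma^k)_\alpha P_{ba}(\partial_a^k+W_a^k),\qquad
Q'_\alpha=(\sigma^kf_b)_\alpha P_{ba}(-\partial_a^k+W_a^k),
\]
and $h'[\Phi]=\frac14\sum_\alpha(\|Q'_\alpha\Phi\|^2+\|Q'^\dagger_\alpha\Phi\|^2)\ge0$. We claim that
\begin{equation}\label{hprime}
h'[\Phi]=\int\Big(\half|P\nabla\Phi|^2+\half|P\nabla W|^2|\Phi|^2+\langle\Phi,H_F'\Phi\rangle\Big)+O(R^{-1/2}),
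\end{equation}
where $H'_F$ is $H_F$ with both fermions projected by $P$. For constant $P$ this is exact, being the trace of Eq.~(\ref{alg}) with the colors restricted to $\fm$. For variable $P$, the integrations by parts add terms bounded by $C|\nabla P|\,|\Phi|(|\nabla\Phi|+|\nabla W||\Phi|)$. By Eq.~(\ref{hyp}) these integrate to $O(R^{-1/2})$.

The rest of the energy density is gauge invariant. On the slice it equals
\[
\half|\partial_u\Phi|^2+\half|\partial_uW|^2|\Phi|^2+\langle\Phi,H_F^\fl(u)\Phi\rangle+O(|y|)|\Phi|^2 .
\]
The last term is the Yukawa coupling of an $\fl$-fermion to an $\fm$-fermion.

At fixed $y$, the function $U(u)=W(u+y)$ differs from $W(u)$ by an affine function with gradient $O(|y|^2)$. By Eq.~(\ref{alg}), the first three terms integrate over $u$ to the sum of squares of the $\fl$-supercharges built from $U$. These differ from the true $\fl$-supercharges by $O(|y|^2)$. The triangle inequality now gives
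\begin{equation}\label{split}
h[\Phi]=h'[\Phi]+\big(h_\fl[\varphi]^{1/2}+o(1)\big)^2+o(1).
\end{equation}
Here $h_\fl$ acts on $u$ and on the $\fl$-fermions, and the result is integrated over $y$.

\subsection{Lower bound}\label{lower}

Let $\lambda$ be in the essential spectrum of the sector $n_F=n$. By Rellich's theorem a singular Weyl sequence tends to zero locally. Cutting it off gives normalized states $\Phi\in C_c^\infty$, supported in $|x|\ge k$, with $h[\Phi]\le\lambda+o(1)$ as $k\to\infty$ \cite{CFKS}.

Take a radial bump function $\zeta$ of radius $k^{1/4}$ with $\int\zeta^2=1$, and put
\[
\zeta_p(x)^2=\int_G\zeta(x-gp)^2\,dg .
\]
These functions are gauge invariant and Lipschitz. They satisfy $\int\zeta_p^2\,dp=1$ and $\int|\nabla\zeta_p|^2dp\le Ck^{-1/2}$. The localization formula \cite{CFKS} gives
\[
\int h[\zeta_p\Phi]\,dp\le h[\Phi]+Ck^{-1/2}.
\]
We may therefore assume that $\Phi$ is supported within distance $k^{1/4}$ of one orbit $Gp$.

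Since $|H_F|\le C|x|$, the second bound in Eq.~(\ref{hyp}) holds with $R$ comparable to $|p|$. Hence the support contains a point $q$ with $|\nabla W(q)|^2\le C|q|$. Put $R=|q|\ge k$. Along a subsequence $q/R$ tends to a commuting triple $\bx$, and the supports lie in tubes with $\varepsilon\to0$. On the supports $|\nabla W|\le CR^{5/4}$, so Eq.~(\ref{pot}) gives the first bound in Eq.~(\ref{hyp}).

Keep only the $y$-derivatives in the kinetic energy. Using Eq.~(\ref{pot}) and $H_F(x)=RH_F(\bx)+O(\varepsilon R)$, we get
\begin{equation}\label{crude}
h[\Phi]\ge(1-C\varepsilon)\langle\varphi,H_R\varphi\rangle-C\varepsilon R-o(1).
\end{equation}
Thus $\langle\varphi,H_R\varphi\rangle=o(R)$. Because the gap is of order $R$, the projection $v(u)=\langle\Omega_R,\varphi(u,\cdot)\rangle$ has $\|v\|\to1$.

The state $v$ is $L$-invariant and has $n-d+d_\fl$ fermions. The form $h_\fl$ is nonnegative and does not act on the transverse variables, so
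\[
h_\fl[\varphi]\ge h_\fl[v]\ge E_\fl(n-d+d_\fl)\,\|v\|^2 .
\]
Equation~(\ref{split}) now yields $\lambda\ge\Sigma_n$.

\subsection{Trial states}\label{trial}

Let $\Sigma_n$ be finite and attained by $\fl$. Take a normalized physical state $v\in C_c^\infty$ of the $\fl$-model with $n-d+d_\fl$ fermions. Define $\Phi$ by
\[
\varphi=\theta(|y|)\,\Omega_R(y)\otimes v(u-R\bx),
\]
where $\theta$ is a fixed cutoff equal to one near zero. On the support $x-R\bx$ is bounded.

Gauge invariance bounds the derivative of $\Phi$ along $[\xi,x]=R[\xi,\bx]+O(|\xi|)$ by $C|\xi||\Phi|$. Derivatives along the slice have norm $O(R^{1/2})$. Hence derivatives along $\cal T$ have norm $O(R^{-1/2})$, and Eq.~(\ref{hyp}) holds.

On the support $P\nabla W=R\,\bx\times y+O(|y|)$. Up to errors of norm $O(R^{-1/2})$, the operators $Q'$ and $Q'^\dagger$ therefore act as the supercharges built from $\half R\langle y,\bx\times y\rangle$. By Eq.~(\ref{alg}) the Hamiltonian of these supercharges is $H_R$, so they annihilate $\Omega_R$. Thus $h'[\Phi]\to0$, and Eq.~(\ref{split}) gives $h[\Phi]\to h_\fl[v]$.

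Choose a minimizing sequence $v_k$ and let $R_k\to\infty$ sufficiently fast. After normalization, the states $\Phi_k$ tend weakly to zero and $h[\Phi_k]\to\Sigma_n$. So $\Sigma_n$ is the bottom of the essential spectrum.

To obtain the whole half-line we use two further facts. First, the spectral projection below $\Sigma_n-\eta$ has finite rank for each $\eta>0$. The spectral measures $\nu_k$ of the $\Phi_k$ therefore satisfy $\int|E-\Sigma_n|\,d\nu_k\to0$. This implies that $(H-\Sigma_n)\Phi_k\to0$ in the dual of the form domain.

Second, the motion along the central direction $\bx$ is free, so
\[
\half\|\bx\cdot\partial_uv_k\|^2\le h_\fl[v_k]-\Sigma_n\to0 .
\]
It follows that the radial derivative $\partial_{|x|}\Phi_k$ tends to zero in norm. Now, for real $\kappa$,
\[
(H-\Sigma_n-\half\kappa^2)\,e^{i\kappa|x|}\Phi_k
=e^{i\kappa|x|}\Big(H-\Sigma_n-i\kappa\,\partial_{|x|}-i\kappa\frac{3d-1}{2|x|}\Big)\Phi_k .
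\]
Multiplication by $e^{\pm i\kappa|x|}$ is bounded on the form domain, and hence on its dual. The right-hand side therefore tends to zero in that dual, and $\Sigma_n+\half\kappa^2$ belongs to the spectrum. This proves Proposition~\ref{hvz}.

\subsection{Fixed angular momentum for SU(2)}\label{fixedj}

Replace $G$ by $K$ and $L$ by $K_0$, and let the wave functions carry the additional index in $V_j$. The space $\cal N$ is the upper $2\times2$ block of $x$. The slice is the previous one with $u$ restricted to multiples of $\bx$. The state $\Omega_R$ is a Gaussian in $|y|$ times $\omega$, and it is $K_0$-invariant.

The localization in Appendix~\ref{lower} works with averages over $K$. Equation~(\ref{crude}) is unchanged, since it uses only the $y$-derivatives. If the channel has essential spectrum, we obtain a function $v$ with $\|v\|\to1$. The group $K_0$ fixes the line of $\bx$ pointwise, so the values of $v$ are $K_0$-invariant vectors in $F_{n_F-2}\otimes V_j$. Such a nonzero vector must therefore exist.

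Conversely, given such a vector, multiply it by a compactly supported function on the line to obtain $v$. Define $\Phi$ as in Appendix~\ref{trial}, and extend $P$ covariantly under $K$. The two directions $x_3^1,x_3^2$ are now tangent to the orbit. Derivatives along them have norm $O(R^{-1/2})$, by the argument used for $\cal T$.

The derivation of Eq.~(\ref{split}) then goes through with $\fl$ abelian, and gives $h[\Phi]\to\half\|v'\|^2$. This can be made arbitrarily small by widening $v$. Multiplication by $e^{i\kappa|x|}$ preserves the channel, so its spectrum is $[0,\infty)$.

\end{document}
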